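# Kubo's formula in a mobility gap is exact at finite voltage

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Roeck, Elgart and Fraas derived Kubo's formula for the Hall conductance of a disordered lattice system when the voltage $\beta$ and the switching rate $\epsilon$ tend to zero along a curve $\epsilon=e^{-\beta^{-p}}$. Under their hypotheses we remove every relation between the two parameters. As $\epsilon\to0$, the measured conductance converges to the Kubo conductance uniformly for $0<|\beta|\le\beta_0$, at an essentially optimal power rate. Thus the adiabatic and weak-field limits commute, and the adiabatic Hall current is exactly linear on a fixed interval of voltages. We also prove almost sure convergence, and an estimate without time averaging.

## 1. Results

### Setting

We use the setting of [DEF]. Let $e_x$ be the standard basis of $\ell^2(\mathbb Z^2)$ and $|x|$ the maximum norm. Write $\langle a\rangle=1+|a|$ and $Q_n(x)=\{y:|y-x|\le n\}$. Let $H$ be a random self-adjoint operator, and let $H^S$ be its restriction to $S\subset\mathbb Z^2$. We assume the following, with deterministic constants.

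**(H1)** $\|H\|\le C$, and $H(x,y)=0$ for $|x-y|>r$, where $r\in\mathbb N$.

**(H2)** $H^S$ and $H^{S'}$ are independent whenever $\operatorname{dist}(S,S')>r$.

**(H3)** There are $q\in(0,1)$, $c_0>0$ and an open interval $I_{\rm loc}$ containing the Fermi energy $E_F$ such that
$$\mathbb E\,|(H^S-E-i\eta)^{-1}(x,y)|^q\le Ce^{-c_0|x-y|}$$
for $E\in I_{\rm loc}$, $\eta\ne0$, $x\in\mathbb Z^2$, $S=\mathbb Z^2$ or $S=Q_n(x)$, and $y\in S$.

These conditions are contained in Assumptions 2.2–2.4 of [DEF]. Nothing is assumed about the spectrum outside $I_{\rm loc}$.

Let $\Lambda_k$ be multiplication by the indicator of $\{x_k\ge0\}$. Fix a real $g\in C^\infty(\mathbb R)$ with $g=0$ on $(-\infty,-1]$ and $g=1$ on $[0,\infty)$. Let $U(t,s)$ be the propagator of
$$H(t)=H+\beta g(\epsilon t)\Lambda_2 .$$
For $t\ge0$ this Hamiltonian equals $H_\beta:=H+\beta\Lambda_2$. Put
$$P=1_{(-\infty,E_F)}(H),\qquad \rho_t=U(t,-1/\epsilon)\,P\,U(-1/\epsilon,t),\qquad J=i[H,\Lambda_1].$$
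The current, the measured conductance and the Kubo conductance are
$$j(t)=\operatorname{tr}J(\rho_t-P),\qquad \sigma(\beta,\epsilon)=\frac\epsilon\beta\int_0^{1/\epsilon}j(t)\,dt,\qquad \sigma_H=-i\operatorname{tr}P\big[[P,\Lambda_1],[P,\Lambda_2]\big].$$
The factor $-i$, not displayed in [DEF], makes $\sigma_H$ real, as in [EGS].

### Previous results

With a spectral gap at $E_F$, Kubo's formula was justified in [ASY, ES]. Its power-law corrections then vanish [KS, BDFL, MM].

With only a mobility gap, Bouclet, Germinet, Klein and Schenker [BGKS] derived the formula for the conductivity when the field is sent to zero first. The physical regime is the opposite one, $\epsilon\ll\beta$. The best result known to me in that regime is the following.

> **Theorem** ([DEF, Theorem 1.1]). There is $p>0$ such that, for small $\beta>0$ and $\epsilon=e^{-\beta^{-p}}$, one has $\mathbb E|\sigma-\sigma_H|\le e^{-\beta^{-p/2}}$.

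The local adiabatic theorem behind this result requires $\epsilon$ to lie between a stretched exponential in $1/\beta$ and a high power of $\beta$. The authors pose the existence of the joint limit $\epsilon\ll\beta\to0$ as the problem of linear response. They expect the two orders of limits to differ, and they suggest that time averaging is needed [DEF, §§1.2–1.3].

### New results

**Theorem 1.** *Assume (H1)–(H3) and let $0<\kappa<q$. There are $\beta_0>0$ and $C<\infty$ such that the following hold for all $0<|\beta|\le\beta_0$ and $0<\epsilon\le\frac12$.*

*(a) Uniform convergence:*
$$\mathbb E|\sigma(\beta,\epsilon)-\sigma_H|\le C\epsilon^{1-\kappa}(|\beta|+\epsilon)^{q-1}\le C\epsilon^{q-\kappa}.$$

*(b) Without time averaging: for every $t\in[0,1/\epsilon]$,*
$$\mathbb E|\beta^{-1}j(t)-\sigma_H|\le C(|\beta|+\epsilon)^{q-\kappa}\log^2\epsilon .$$

*(c) Almost surely there is $C_\omega<\infty$ such that, for all these $\beta$ and $\epsilon$ simultaneously,*
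$$|\beta\sigma(\beta,\epsilon)-\beta\sigma_H|\le C_\omega\,\epsilon^{1-\kappa}.$$

Part (a) solves the problem of linear response for this model: the joint limit equals $\sigma_H$ along every path, and the two orders of limits agree. By (c), almost surely
$$\lim_{\epsilon\to0}\sigma(\beta,\epsilon)=\sigma_H\qquad\text{for every fixed }0<|\beta|\le\beta_0 .$$
By (b), no averaging is needed when $\beta,\epsilon\to0$ with $\epsilon\ge e^{-|\beta|^{-p}}$ and $p<q/2$.

If the static operator $H_\beta$ is also localized, the voltage need not be small.

**Theorem 2.** *Assume (H1)–(H3). Let $g$ be nondecreasing, and let $\beta\neq0$ satisfy $[E_F-|\beta|,E_F+|\beta|]\subset I_{\rm loc}$. Suppose that $H_\beta$ obeys a bound of the form (H3), with $S=\mathbb Z^2$, on a neighbourhood of the closed segment from $E_F$ to $E_F+\beta$. Then $\mathbb E|\sigma(\beta,\epsilon)-\sigma_H|\le C_{\beta,\kappa}\,\epsilon^{1-\kappa}$ for all $\kappa\in(0,1)$ and $0<\epsilon\le\frac12$.*

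The exponent $q$ in the uniform bound of Theorem 1(a) cannot be increased.

**Proposition 3.** *For every $q'\in(q,1]$ there is a model satisfying (H1)–(H3) for which $\liminf_{\beta\to0}\mathbb E|\sigma(\beta,\epsilon)-\sigma_H|\ge c\,\epsilon^{q'}$ for all small $\epsilon$.*

### Method

The argument of [DEF] follows localized states through the driving, and their hybridization limits the accessible times. We do not follow individual states. Instead we prove three facts.

1. An exact identity expresses $j(t)-\beta\sigma_H$ through $[\rho_t,H_\beta]$ (§4).
2. Slow driving confines this commutator to energies within $O(|\beta|+\epsilon^{1-\theta})$ of $E_F$, for any $\theta>0$, whatever the spectrum (§5).
3. At those energies $H_\beta$ transports almost no charge along the voltage step (§6).

Several ingredients have a history. The identity in §4 is the change-of-projection formula for the Schwinger cocycle (cf. [PS]). Complex time is a classical device in adiabatic theory [JKP], and energy windows set by the total variation of the drive appear in a many-body setting in [YW]. The use of rare barriers goes back to Simon and Spencer [SS]. The two-box argument in §3 is a version of the one in [ETV]. Algebras of local operators and cutoffs by localization centres are used in related ways in [EGS, BSS, BY].

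## 2. Conventions

Put $\theta=\kappa/6$ and $v=\int|g'|$. Fix $\gamma\in(0,1]$, $\beta_1>0$ and a compact interval $I\subset I_{\rm loc}$ centred at $E_F$, such that
$$(1+v+4\gamma)\beta_1<|I|.$$
We always assume $|\beta|\le\beta_1$. Constants $C,c$ may depend on these choices, but not on $\beta,\epsilon,t$. Define
$$\delta=\gamma|\beta|+\epsilon^{1-\theta},\qquad \Delta=\tfrac12v|\beta|+\delta,\qquad E_*=E_F+\tfrac12\beta,\qquad L=\log^2\epsilon,$$
$$I_*=[E_*-\Delta-\delta,\ E_*+\Delta+\delta],\qquad I_\beta=I\cap(I+\beta).$$
There is $\epsilon_0>0$ such that $I_*\subset I_\beta$ and $L\ge1$ for $\epsilon\le\epsilon_0$. Note that $e^{-cL}=O(\epsilon^\infty)$, meaning $O(\epsilon^n)$ for every $n$.

Put $H_+=H+\beta$ and $H_-=H$. Write $G_\pm(z)$ and $G_\beta(z)$ for the resolvents of $H_\pm$ and $H_\beta$. If $\operatorname{Re}z\in I_\beta$, then (H3) applies to both $G_+(z)$ and $G_-(z)$. Let $\mu=c_0/4$.

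### Two elementary bounds

Let $h$ be a bounded 1-Lipschitz function on $\mathbb Z^2$. By (H1), $\|e^{\epsilon h}He^{-\epsilon h}-H\|\le C\epsilon$. Gronwall's inequality gives
$$\|e^{\epsilon h}U(t,s)e^{-\epsilon h}\|\le e^{C\epsilon|t-s|}.\tag{2.1}$$
The same holds for the groups generated by $H_\pm$ and $H_\beta$.

Let $\phi$ be Lipschitz and supported in $I_\beta$. Then $|\phi(E)-\phi(E')|\le C\operatorname{Lip}(\phi)|E-E'|^{1/2}$. Convolution with the Poisson kernel therefore gives, for self-adjoint $K$ and $\eta>0$,
$$\Big\|\phi(K)-\frac1{2\pi i}\int\phi(E)\big[(K-E-i\eta)^{-1}-(K-E+i\eta)^{-1}\big]dE\Big\|\le C\operatorname{Lip}(\phi)\sqrt\eta .\tag{2.2}$$

### An algebra of local operators

Our operators depend on $\epsilon$, on $\beta$, and on times in $[-1/\epsilon,1/\epsilon]$. All bounds below are uniform in $\beta$ and the times.

A family $X$ of random operators belongs to $\mathcal A$ if there is $k$ such that $\|X\|\le C\epsilon^{-k}$ almost surely and
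$$\mathbb E|X(x,y)|\le C_n\epsilon^{-k}(1+\epsilon|x-y|)^{-n}\quad\text{for all }n.$$
We define three subsets of $\mathcal A$.

- For $l=1,2$, $X\in\mathcal A_l$ if also $\mathbb E|X(x,y)|\le C_n\epsilon^{-k}(1+\epsilon|x_l|)^{-n}$ for some $k$ and all $n$.
- $X\in\mathcal N$ if also $\sup_{x,y}\mathbb E|X(x,y)|=O(\epsilon^\infty)$.

Write $X\equiv Y$ if $X-Y\in\mathcal N$. For random numbers, write $\xi\approx\xi'$ if $\mathbb E|\xi-\xi'|=O(\epsilon^\infty)$.

Different bounds on one matrix element can be combined by taking their geometric mean. Also, for $X,Y\in\mathcal A$ and a suitable $k$, Cauchy–Schwarz gives
$$\mathbb E|X(x,w)Y(w,y)|\le C\epsilon^{-k}\big(\mathbb E|X(x,w)|\;\mathbb E|Y(w,y)|\big)^{1/2}.$$
Summing over $w$ shows that $\mathcal A$ is a $*$-algebra and that $\mathcal A_1,\mathcal A_2,\mathcal N$ are two-sided $*$-ideals. All four are closed under integration over the time parameters. Moreover $[\Lambda_l,\mathcal A]\subset\mathcal A_l$, because $[\Lambda_l,X](x,y)\ne0$ forces $|x_l|\le|x-y|$.

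Since $\|X\|_1\le\sum_{x,y}|X(x,y)|$, elements of $\mathcal A_1\cap\mathcal A_2$ are almost surely trace class, and
$$X,Y\in\mathcal A_1\cap\mathcal A_2,\quad X\equiv Y\quad\Longrightarrow\quad\operatorname{tr}X\approx\operatorname{tr}Y.\tag{2.3}$$
We use $\operatorname{tr}XY=\operatorname{tr}YX$ only for bounded $X,Y$ with both products trace class, where it follows from Lidskii's theorem.

By (2.1), $U(t,s)\in\mathcal A$. Call a deterministic smooth function $\phi$ *tame* if it is supported in a fixed bounded interval and $\|\phi^{(n)}\|_\infty\le C_n\epsilon^{-n}$ for all $n\ge0$. Its Fourier transform obeys $|\hat\phi(t)|\le C_n(1+\epsilon|t|)^{-n}$. Fourier inversion and (2.1) then give
$$|\phi(K)(x,y)|\le C_n\epsilon^{-1}(1+\epsilon|x-y|)^{-n},\qquad K\in\{H_+,H_-,H_\beta\}.\tag{2.4}$$
In particular $\phi(K)\in\mathcal A$.

## 3. Localization centres

**Lemma 4.** *Almost surely $H$ has pure point spectrum in $I$. Its eigenprojections $\pi_\lambda$ satisfy*
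$$\mathbb E\sum_{\lambda\in I}\|\pi_\lambda e_x\|\,\|\pi_\lambda e_y\|\le Ce^{-c|x-y|}.\tag{3.1}$$

*Proof.* The sum is at most 1, so we may assume $n=\lfloor|x-y|/3\rfloor>r$. Let $Q=Q_n(x)$. Consider the rational vector function $\psi_E=(H^Q-E)^{-1}e_x$, with removable singularities removed. Let $\Sigma_x$ be the set of $E\in I$ which are poles of $\psi$ or satisfy
$$\|1_{Q\setminus Q_{n-r}(x)}\psi_E\|\ge e^{-\mu n}.$$
By (H3), Fatou's lemma and Markov's inequality, $\mathbb P(E\in\Sigma_x)\le Ce^{-cn}$ for each fixed $E\in I$.

The square of the displayed norm is a rational function of degree at most $2|Q|$ that vanishes at infinity. Hence $\Sigma_x$ is a union of at most $Cn^2$ closed intervals, possibly points. Define $\Sigma_y$ likewise; it is independent of $\Sigma_x$ by (H2). If the two sets meet, a left endpoint of an interval of one lies in the other. Therefore
$$\mathbb P(\Sigma_x\cap\Sigma_y\neq\emptyset)\le Cn^2e^{-cn}.$$

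For $E\in I\setminus\Sigma_x$ we have $(H-E)\psi_E=e_x+\xi_E$, where $\xi_E$ is supported in $Q_{n+r}(x)$ and $\|\xi_E\|\le Ce^{-\mu n}$. Take a spectral representation of $H$, in which $e_w$ becomes $\hat e_w(E)$. The preceding identity gives $\hat e_x(E)=-\sum_w\xi_E(w)\hat e_w(E)$ for spectrally almost every $E\in I\setminus\Sigma_x$. Thus
$$\|1_{I\setminus\Sigma_x}(H)e_x\|\le Cn^2e^{-\mu n},$$
and similarly for $y$.

When $\Sigma_x\cap\Sigma_y=\emptyset$, split $I$ into $I\setminus\Sigma_x$ and $\Sigma_x\subset I\setminus\Sigma_y$. Cauchy–Schwarz bounds both the sum in (3.1) and $\sup_t|(e^{-itH}1_I(H))(x,y)|$ by $Cn^2e^{-\mu n}$. This proves (3.1).

It also shows that $\sum_x\sup_t|(e^{-itH}1_I(H))(x,y)|<\infty$ almost surely. The orbit of $1_I(H)e_y$ is then precompact, so this vector lies in the pure point subspace. ∎

By (3.1), almost surely each function $x\mapsto\|\pi_\lambda e_x\|$ is summable. Let $x_\lambda$ be its first maximizer in a fixed enumeration of $\mathbb Z^2$. For $S\subset\mathbb Z^2$ put
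$$R_S=\sum_{\lambda\in I:\ x_\lambda\in S}\pi_\lambda .$$
This is a spectral projection of $H$. From (3.1) and $\|\pi_\lambda e_x\|\le\|\pi_\lambda e_{x_\lambda}\|$ we get
$$\mathbb E|R_S(x,y)|\le Ce^{-c|x-y|},\qquad \mathbb E\|R_Se_x\|^2\le Ce^{-c\operatorname{dist}(x,S)}.\tag{3.2}$$

Finally, $P$ is the sum of a fixed smooth function of $H$ and a bounded function of $H$ supported in $I$. By (2.4) with $\epsilon=\frac12$ and by (3.1), $\mathbb E|P(x,y)|\le C_n\langle x-y\rangle^{-n}$ for all $n$. Consequently $P\in\mathcal A$, $\mathbb E|\sigma_H|<\infty$, and the random variable
$$A:=\sum_{x,y}\langle x_1\rangle^{-2}\,|[\Lambda_2,P](x,y)|$$
has finite expectation.

## 4. An exact formula for the current

Duhamel's formula gives
$$\rho_t-P=-i\beta\int_{-1/\epsilon}^tg(\epsilon s)\,U(t,s)[\Lambda_2,P]U(s,t)\,ds\ \in\mathcal A_2.\tag{4.1}$$
By (2.1), $\|JU(t,s)e_x\|\le Ce^{-\epsilon|x_1|}\le C\epsilon^{-2}\langle x_1\rangle^{-2}$. So on the event $A<\infty$ the current is defined for all $\beta,\epsilon$, and
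$$\beta^{-1}j(t)=-i\int_{-1/\epsilon}^tg(\epsilon s)\operatorname{tr}\big(U(s,t)JU(t,s)[\Lambda_2,P]\big)\,ds.$$
The right side also makes sense at $\beta=0$.

By Duhamel's formula, each $\beta$-derivative of $U$ costs a factor $C/\epsilon$ in the weighted norm (2.1). In the rescaled time $\epsilon t$ the generator is $\epsilon^{-1}(H+\beta g\Lambda_2)$, so an $\epsilon$-derivative costs $C/\epsilon^2$. Hence
$$|\partial_\beta^n(\beta^{-1}j(t))|+|\partial_\beta^n\sigma|\le C_nA\,\epsilon^{-n-3},\qquad|\partial_\epsilon\sigma|\le CA\,\epsilon^{-5}.\tag{4.2}$$
The case $n=0$ proves both theorems for $\epsilon$ bounded away from zero. From now on $\epsilon\le\epsilon_0$, and we decrease $\epsilon_0$ when convenient.

For a projection $\rho\in\mathcal A$ and an operator $B\in\mathcal A$ with $[\rho,B]\in\mathcal A_2$, define
$$\Omega(\rho,B)=i\operatorname{tr}\rho\big[[\rho,\Lambda_1],[\rho,B]\big].$$

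**Lemma 5.** *Let $\rho,\rho'\in\mathcal A$ be projections, $D=\rho-\rho'$, and $B\in\mathcal A$. Suppose that either $B\in\mathcal A_2$, or both $D$ and $[\rho',B]$ lie in $\mathcal A_2$. Then*
$$\Omega(\rho,B)-\Omega(\rho',B)=i\operatorname{tr}D[B,\Lambda_1].$$

*Proof.* Write $\partial X=[X,\Lambda_1]$ and $K_\rho=[\rho,\partial\rho]\in\mathcal A_1$. By cyclicity, $\Omega(\rho,B)=i\operatorname{tr}K_\rho[\rho,B]$.

Applying $\partial$ to $\rho^2=\rho$ gives $\partial\rho=\rho(\partial\rho)+(\partial\rho)\rho$ and $\rho(\partial\rho)\rho=0$. Hence $[K_\rho,\rho]=-\partial\rho$.

Next,
$$K_\rho[\rho,B]-K_{\rho'}[\rho',B]=(K_\rho-K_{\rho'})[\rho,B]+K_{\rho'}[D,B].$$
If $D\in\mathcal A_2$, then $K_\rho-K_{\rho'}\in\mathcal A_2$. So in either case, after the two commutators on the right are expanded, every product and its cyclic permutations lie in $\mathcal A_1\cap\mathcal A_2$. The trace of the right side therefore equals
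$$\operatorname{tr}\big([K_\rho-K_{\rho'},\rho]+[K_{\rho'},D]\big)B=\operatorname{tr}\big([K_\rho,\rho]-[K_{\rho'},\rho']\big)B=-\operatorname{tr}(\partial D)B.$$
The operator $\partial(DB)$ is trace class and has zero diagonal. So the last expression equals $\operatorname{tr}D\,\partial B$. ∎

Take $\rho=\rho_t$, $\rho'=P$ and $B=H_\beta$. Since $[P,H_\beta]=\beta[P,\Lambda_2]$, we have $\Omega(P,H_\beta)=-\beta\sigma_H$. Thus
$$j(t)=\beta\sigma_H+\Omega(\rho_t,H_\beta).\tag{4.3}$$
Taking $\rho'=0$ instead gives
$$\Omega(\rho,B)=i\operatorname{tr}\rho[B,\Lambda_1]\qquad(B\in\mathcal A_2).\tag{4.4}$$

## 5. Slow driving transfers little energy

Let $\Pi_+=1_{(E_*+\Delta,\infty)}(H_\beta)$ and $\Pi_-=1_{(-\infty,E_*-\Delta)}(H_\beta)$. The next lemma is deterministic and uses no spectral assumption.

**Lemma 6.** *For every $n\ge1$,*
$$\|\Pi_+\rho_0\|+\|\Pi_-(1-\rho_0)\|\le C_n(\epsilon/\delta)^n\le C_n\epsilon^{\theta n}.$$

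*Proof.* For real $\alpha$ set
$$g_\alpha(s)=\sum_{k=0}^n\frac{(i\alpha)^k}{k!}g^{(k)}(s),\qquad K_\alpha(s)=H-E_F+\beta g_\alpha(s)\big(\Lambda_2-\tfrac12\big).$$
For all $\alpha$ we have $K_\alpha(-1)=H-E_F$ and $K_\alpha(0)=H_\beta-E_*$. Direct differentiation gives
$$\|\partial_\alpha K_\alpha-i\partial_sK_\alpha\|\le C|\beta||\alpha|^n.\tag{5.1}$$

Let $V_\alpha(s,s')$ be the propagator of $i\epsilon\,\partial_s\psi=K_\alpha(s)\psi$, and write $V_\alpha=V_\alpha(0,-1)$. Then $V_0$ equals $U(0,-1/\epsilon)$ up to a phase.

Choose $\alpha_0=\alpha_0(n,g,\gamma)>0$ so that $\int|\operatorname{Im}g_\alpha|\le(v+\gamma)|\alpha|$ for $|\alpha|\le\alpha_0$. For these $\alpha$ and $-1\le s\le0$, Gronwall's inequality and $\|\Lambda_2-\frac12\|=\frac12$ give
$$\|V_\alpha(0,s)\|\,\|V_\alpha(s,-1)\|\le e^{|\alpha|(v+\gamma)|\beta|/(2\epsilon)}\le e^{|\alpha|(\Delta-\delta/2)/\epsilon}.\tag{5.2}$$

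We also have
$$\partial_\alpha V_\alpha=-\frac i\epsilon\int_{-1}^0V_\alpha(0,s)\,\partial_\alpha K_\alpha(s)\,V_\alpha(s,-1)\,ds,$$
$$\partial_s\big[V_\alpha(0,s)K_\alpha(s)V_\alpha(s,-1)\big]=V_\alpha(0,s)\,\partial_sK_\alpha(s)\,V_\alpha(s,-1).$$
Together with (5.1) and (5.2), these identities yield
$$\Big\|\partial_\alpha V_\alpha-\frac1\epsilon\big((H_\beta-E_*)V_\alpha-V_\alpha(H-E_F)\big)\Big\|\le\frac{C|\beta|}\epsilon|\alpha|^ne^{|\alpha|(\Delta-\delta/2)/\epsilon}.$$

For $0\le\alpha\le\alpha_0$ put
$$X_\alpha=\Pi_+e^{-\alpha(H_\beta-E_*)/\epsilon}\,V_\alpha\,e^{\alpha(H-E_F)/\epsilon}P.$$
The factor to the left of $V_\alpha$ has norm at most $e^{-\alpha\Delta/\epsilon}$. The factor to its right has norm at most 1. Therefore
$$\|\Pi_+\rho_0\|=\|X_0\|\le\|X_{\alpha_0}\|+\int_0^{\alpha_0}\|\partial_\alpha X_\alpha\|\,d\alpha\le e^{-\alpha_0\delta/(2\epsilon)}+\frac{C|\beta|}\epsilon\int_0^\infty\alpha^ne^{-\alpha\delta/(2\epsilon)}d\alpha.$$
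Since $|\beta|\le\delta/\gamma$, this is at most $C_n(\epsilon/\delta)^n$. For the other term, use $\Pi_-$, $1-P$ and $-\alpha_0\le\alpha\le0$. ∎

## 6. Barriers along the voltage step

The hypotheses of Theorem 1 include no fractional moment or Wegner bound for $H_\beta$. The following substitute uses the fact that the voltage step is one-dimensional.

**Proposition 7.** *For every $N\ge1$ there are $\beta_0\in(0,\beta_1]$ and $C$ such that*
$$\mathbb E\big\|[\Lambda_1,\phi(H_\beta)]e_y\big\|\le C\operatorname{Lip}(\phi)\langle y_1\rangle^{-N}\tag{6.1}$$
*for all $|\beta|\le\beta_0$, all $y\in\mathbb Z^2$, and all deterministic Lipschitz $\phi$ supported in $I_\beta$.*

We use the Lovász local lemma in the following form [AS, Lemma 5.1.1]. Suppose that each of finitely many events $F_i$ is independent of the family of all its non-neighbours in some graph. If numbers $p_i\in[0,1)$ satisfy $\mathbb P(F_i)\le p_i\prod_{j\sim i}(1-p_j)$, then $\mathbb P(\bigcap_iF_i^c)\ge\prod_i(1-p_i)$.

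*Proof.* We may assume that $d=|y_1|$ is large. We treat $y_1=-d$; the other case is its mirror image. Put
$$\eta=d^{-2N},\qquad z=E\pm i\eta\quad(E\in I_\beta),\qquad u=G_\beta(z)e_y .$$
By (2.2) it suffices to prove $\mathbb E\|\Lambda_1u\|\le Cd^{-N}$, uniformly in $E$.

**Step 1: an equation along the step.** From $(H_\beta-z)u=e_y$ we obtain
$$(H_+-z)\Lambda_2u=\Lambda_2e_y+[H,\Lambda_2]u,$$
$$(H_--z)(1-\Lambda_2)u=(1-\Lambda_2)e_y-[H,\Lambda_2]u.$$
Let $\sharp=+$ if $y_2\ge0$, and $\sharp=-$ otherwise. Then
$$u=G_\sharp e_y+Ku,\qquad K=(G_+-G_-)[H,\Lambda_2].\tag{6.2}$$
Here $K(x,w)=0$ unless $w$ lies in the strip $S_0=\{|w_2|\le r\}$.

**Step 2: moment bounds.** Put $\nu=q/2$ and $\|X\|_x=\sum_w|X(x,w)|e^{\mu|x-w|}$. For $Q=Q_n(x)$, let $G_\pm^Q$ be the resolvent of $H_\pm^Q$, extended by zero. We have $G_+-G_-=-\beta G_+G_-$ and
$$(G_\pm-G^Q_\pm)(x,w)=-\sum_{x'\in Q,\ w'\notin Q}G_\pm^Q(x,x')H(x',w')G_\pm(w',w).$$
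Subadditivity of $t^\nu$, Cauchy–Schwarz and (H3) give
$$\mathbb E\|G_+-G_-\|_x^\nu\le C|\beta|^\nu,\qquad\mathbb E\|G_\pm-G_\pm^{Q_n(x)}\|_x^\nu\le Ce^{-cn}.$$

Choose $C_0$ with $\|X[H,\Lambda_2]\|_x\le C_0\|X\|_x$ for all $X$ and $x$. For $a\in\mathbb Z$ define
$$k(a)=C_0\max\{\|G_+-G_-\|_x:\ x\in S_0,\ x_1=a\}.$$
Define $k_n(a)$ in the same way, with $G_\pm^{Q_n(x)}$ in place of $G_\pm$. Then $k_n(a)$ depends only on $H$ restricted to $\{|x_1-a|\le n\}$, and
$$\mathbb E\,k(a)^\nu\le C|\beta|^\nu,\qquad\mathbb E|k(a)-k_n(a)|^\nu\le Ce^{-cn}.\tag{6.3}$$

**Step 3: barriers exist.** Given an integer $m$, call $b\in\mathbb Z\cap[-d/2,0]$ a *barrier* if $k(a)\le\frac12$ whenever $|a-b|\le m$. We claim that for each $\zeta>0$ there are $\beta_0$ and $n_0>r$ such that
$$\mathbb P(\text{no barrier})\le Cde^{-cm}+\exp\Big(-\frac d{10m}e^{-\zeta m}\Big)\tag{6.4}$$
for $|\beta|\le\beta_0$ and $n_0\le m\le d/4$. Here $C,c$ do not depend on $\zeta$.

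Consider the events
$$F_{a,n_0}=\{k_{n_0}(a)>\tfrac18\},\qquad F_{a,n}=\{|k_n(a)-k_{n-1}(a)|>\tfrac1{8n^2}\}\quad(n>n_0).$$
By (6.3) there are $C_1,c_1$, independent of $n_0$, such that
$$\mathbb P(F_{a,n})\le C_1e^{-2c_1n}\quad(n\ge n_0),\qquad\text{provided }|\beta|^\nu\le e^{-2c_1n_0}.$$
This last condition determines $\beta_0$.

Set $p_n=e^{-c_1n}$. We may assume $\zeta\le c_1/2$. Choose $n_0>r$ so large that
$$p_{n_0}\le\tfrac12,\qquad C_1e^{-c_1n_0/2}\le1,\qquad 2\sum_{n\ge n_0}(2n+2r+3)p_n\le\zeta.$$

Fix $b$, and consider the events $F_{a,n}$ with $|a-b|\le m$ and $n_0\le n\le m$. Declare distinct pairs $(a,n)$ and $(a',n')$ to be neighbours if $|a-a'|\le n+n'+r$. By (H2), each event is independent of the family of its non-neighbours. Since $1-p\ge e^{-2p}$ on $[0,\frac12]$,
$$p_n\prod_{(a',n')\sim(a,n)}(1-p_{n'})\ge p_ne^{-\zeta n}\ge\mathbb P(F_{a,n}).$$
By the local lemma, none of these events occurs with probability at least
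$$\prod_{n\ge n_0}(1-p_n)^{2m+1}\ge e^{-\zeta m}.$$
In that case $k_m(a)\le\frac14$ for all $|a-b|\le m$.

This favourable event depends only on $H$ in $\{|x_1-b|\le2m\}$. The multiples of $5m$ in $[-d/2,0]$ therefore give at least $d/(10m)$ independent trials. Finally, by (6.3), the probability that $|k(a)-k_m(a)|>\frac14$ for some $|a|\le d$ is at most $Cde^{-cm}$. This proves (6.4).

**Step 4: a barrier blocks the resolvent.** For each integer $b\in[-d/2,0]$ put
$$Y_b=\sum_{|x_1-b|\le m}|G_\sharp(x,y)|,\qquad Z_b=\sum_{|x_1-b|\le r}\ \sum_{w\in S_0}|K(x,w)|e^{\mu|x-w|}.$$
By (H3),
$$\mathbb EY_b^\nu\le Ce^{-cd},\qquad\mathbb EZ_b^\nu\le C.\tag{6.5}$$
For the first bound, note that $|x_1-y_1|\ge d/4$. For the second, $x$ ranges over a vertical strip and $w$ over a horizontal strip, both of fixed width.

Suppose $b$ is a barrier, and set
$$\psi(x)=2Y_b+\eta^{-1}e^{\mu(|x_1-b|-m)}.$$
Then $\psi(w)\le e^{\mu|x-w|}\psi(x)$ for all $x,w$. Let $\Gamma=\sup_{S_0}|u|/\psi$, which is finite. For $x\in S_0$ there are two cases.

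- If $|x_1-b|>m$, then $|u(x)|\le\eta^{-1}\le\psi(x)$.
- If $|x_1-b|\le m$, then $\|K\|_x\le\frac12$, and (6.2) gives $|u(x)|\le Y_b+\frac12\Gamma\psi(x)\le\frac12(1+\Gamma)\psi(x)$.

Hence $\Gamma\le1$. Inserting $|u|\le\psi$ on $S_0$ into (6.2) gives a bound on a whole vertical strip:
$$\sum_{|x_1-b|\le r}|u(x)|\le C\eta^{-1}(Y_b+e^{-\mu m})(1+Z_b).$$

Let $\Lambda^b$ be the indicator of $\{x_1\ge b\}$. Then $(H_\beta-z)\Lambda^bu=[H,\Lambda^b]u$, and the right side involves only the values of $u$ just estimated. Since $b\le0$,
$$\eta\|\Lambda_1u\|\le\eta\|\Lambda^bu\|\le\min\big\{1,\ C\eta^{-1}(Y_b+e^{-\mu m})(1+Z_b)\big\}.$$

**Step 5: conclusion.** Use $\min(1,t)\le t^{\nu/2}$, sum over the possible $b$, and apply Cauchy–Schwarz and (6.5). With (6.4) this gives
$$\mathbb E\|\Lambda_1u\|\le Cd\,\eta^{-2}e^{-cm}+\eta^{-1}\exp\Big(-\frac d{10m}e^{-\zeta m}\Big),$$
where $c$ does not depend on $\zeta$. Take $m=\lceil M\log d\rceil$ with $cM\ge5N+1$, and then take $\zeta=1/(2M)$. Both terms are $O(d^{-N})$. ∎

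## 7. Reduction to a strip

In this section we assume that (6.1) holds with $N=1+14/\theta$. Put
$$R_\pm=R_{\{\pm x_2>L\}},\qquad R=R_++R_-,\qquad\Theta=1-R,\qquad\chi=1_{\{|x_2|\le2L\}}.$$
Thus $R$ projects onto the localized states centred far from the step. For tame $\phi$ supported in $I_*$, define
$$\phi^\flat=\chi\,\Theta\,\phi(H_\beta)\,\chi\in\mathcal A_2 .$$

**Lemma 8.** *For every such $\phi$:*

1. $(\rho_t-P)R\equiv0\equiv R(\rho_t-P)$;
2. $\phi(H_\beta)R_\pm\equiv R_\pm\phi(H_\pm)\equiv R_\pm\phi(H_\beta)$;
3. $\phi^\flat\equiv\Theta\phi(H_\beta)\equiv\phi(H_\beta)\Theta$.

*Proof.* By (3.2), $\Lambda_2R\equiv R_+\equiv R\Lambda_2$. Thus $[H(t),R]\equiv0$, and Duhamel's formula gives $[U(t,s),R]\equiv0$. Moreover
$$[\Lambda_2,P]R=[\Lambda_2R,P]\equiv[R_+,P]=0.$$
Statement 1 follows from (4.1) and its adjoint.

Let $\pm x_2>L/2$, $\operatorname{Re}z\in I_\beta$ and $|\operatorname{Im}z|=\eta\le1$. The multiplication operator $H_\pm-H_\beta$ vanishes within distance $L/2$ of $x$. By (H3),
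$$\mathbb E\|(G_\beta-G_\pm)e_x\|=\mathbb E\|G_\beta(H_\pm-H_\beta)G_\pm e_x\|\le C\eta^{-2}e^{-cL}.$$
Apply (2.2) with $\eta=\epsilon^n$ and $n$ arbitrary. This gives
$$\big(\phi(H_\beta)-\phi(H_\pm)\big)1_{\{\pm x_2>L/2\}}\equiv0.\tag{7.1}$$
By (3.2), $R_\pm\equiv1_{\{\pm x_2>L/2\}}R_\pm$. This proves the first relation in statement 2. The second follows by applying the first to $\bar\phi$ and taking adjoints.

In particular $\Theta\phi(H_\beta)\equiv\phi(H_\beta)\Theta$. The operator $\phi(H_\pm)$ is a function of $H$ supported in $I$, so $\Theta\phi(H_\pm)=\phi(H_\pm)R_{\{|x_2|\le L\}}$. By (7.1) and (3.2), $\Theta\phi(H_\beta)(1-\chi)\equiv0$. Using $\bar\phi$ and taking adjoints gives $(1-\chi)\Theta\phi(H_\beta)\equiv0$. Statement 3 follows. ∎

Choose a real smooth $f$ supported in $I_*$ such that
$$f(E)=E-E_*\quad\text{for }|E-E_*|\le\Delta,\qquad\|f^{(n)}\|_\infty\le C_n\delta^{1-n}.$$
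This is possible because $\Delta\le C\delta$. For $0\le t\le1/\epsilon$ put $\phi_t=e^{-itf}-1$. Since $\delta\ge\epsilon$, the functions $f$, $\phi_t$ and $\partial_t\phi_t$ are tame. All are supported in $I_*$.

**Lemma 9.** *There are random variables $\xi_t\approx0$ and $\xi\approx0$ such that*
$$|j(t)-\beta\sigma_H|\le\|[\Lambda_1,f^\flat]\|_1+\xi_t\qquad(0\le t\le1/\epsilon),\tag{7.2}$$
$$|\beta|\,|\sigma-\sigma_H|\le3\epsilon\,\|[\Lambda_1,\phi_{1/\epsilon}^\flat]\|_1+\xi.\tag{7.3}$$

*Proof.* Let $B=f(H_\beta)$ and $\Pi_0=1-\Pi_+-\Pi_-$. By Lemma 6,
$$\rho_0=\Pi_-+\Pi_0\rho_0\Pi_0+O(\epsilon^\infty)$$
in norm. The operator $H_\beta-B$ is a function of $H_\beta$ and equals $E_*$ on the range of $\Pi_0$. It therefore commutes with the first two terms on the right. Conjugating by $e^{-itH_\beta}$ gives $[\rho_t,H_\beta]\equiv[\rho_t,B]$ for $0\le t\le1/\epsilon$.

By Lemma 8, $B\equiv f^\flat+B'$, where $B'=R_+f(H_+)+R_-f(H_-)$. The operator $B'$ commutes with $P$, and $B'=RB'=B'R$. So Lemma 8(1) gives $[\rho_t,B']=[\rho_t-P,B']\equiv0$. Hence
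$$[\rho_t,H_\beta]\equiv[\rho_t,f^\flat].\tag{7.4}$$
Both sides lie in $\mathcal A_2$. By (4.3), (2.3) and (4.4),
$$j(t)-\beta\sigma_H\approx\Omega(\rho_t,f^\flat)=i\operatorname{tr}\rho_t[f^\flat,\Lambda_1].\tag{7.5}$$
This proves (7.2).

We now show that the right side of (7.5) is a time derivative, up to a negligible error. Let $W_t=1+\phi_t^\flat$. By Lemma 8(3), $W_t\equiv R+\Theta e^{-itB}$, and
$$W_tW_t^*\equiv1,\qquad\dot W_t\equiv-if^\flat W_t,\qquad(f^\flat)^*\equiv f^\flat.$$
Put $X_t=[\Lambda_1,W_t]W_t^*$. Both $X_t$ and $\dot X_t$ lie in $\mathcal A_1\cap\mathcal A_2$, and
$$\dot X_t\equiv-i[\Lambda_1,f^\flat W_t]W_t^*+iX_tf^\flat\equiv i[f^\flat,\Lambda_1]-i[f^\flat,X_t].$$
By (7.4), $\dot\rho_t\equiv-i[f^\flat,\rho_t]$. Therefore
$$\frac d{dt}(\rho_tX_t)\equiv i\rho_t[f^\flat,\Lambda_1]-i[f^\flat,\rho_tX_t].$$
The last commutator has trace zero, because $\rho_tX_t$ is trace class. Integrate over $[0,1/\epsilon]$, and use $X_0=0$, (2.3) and (7.5). The result is
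$$\beta(\sigma-\sigma_H)\approx\epsilon\operatorname{tr}\rho_{1/\epsilon}X_{1/\epsilon}.$$
Since $\|W_t\|\le3$, this proves (7.3). ∎

**Lemma 10.** *Let $\phi$ be tame and supported in $I_*$, with $\|\phi\|_\infty\le C$ and $\operatorname{Lip}(\phi)\le C\tau$, where $\tau\ge1/\delta$. There are random variables $0\le T_x\le C$ such that*
$$\|[\Lambda_1,\phi^\flat]\|_1\le\sum_{|x_2|\le2L}T_x,\qquad\mathbb ET_x\le C\min\{\delta^{q(1-\theta)},\ \tau\langle x_1\rangle^{-N}\}.\tag{7.6}$$
*In particular, $\mathbb E\|[\Lambda_1,\phi^\flat]\|_1\le CL\,\delta^q\tau^{3\theta}$.*

*Proof.* We have
$$[\Lambda_1,\phi^\flat]=\chi\Theta[\Lambda_1,\phi(H_\beta)]\chi-\chi[\Lambda_1,R]\phi(H_\beta)\chi .$$
Apply $\|X\|_1\le\sum_x\|Xe_x\|$ to the first term and to the adjoint of the second. This gives the first inequality, with
$$T_x=\|[\Lambda_1,\phi(H_\beta)]e_x\|+\|\bar\phi(H_\beta)[\Lambda_1,R]e_x\|.$$
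The bound $\mathbb ET_x\le C\tau\langle x_1\rangle^{-N}$ follows from (6.1) and (3.2).

For the other bound, let $z=E_F+i\delta$. On $I_*$ we have $|E-z|\le C\delta$. Also $G_\beta(z)=(1-\beta G_\beta(z)\Lambda_2)G_-(z)$, and $\|\beta G_\beta(z)\|\le1/\gamma$. Since $\delta\|G_-(z)e_x\|\le1$,
$$\|\phi(H_\beta)e_x\|\le C\delta\|G_-(z)e_x\|\le C\big(\delta\|G_-(z)e_x\|\big)^q\le C\delta^q\sum_w|G_-(z)(w,x)|^q.$$
By (H3), $\mathbb E\|\phi(H_\beta)e_x\|\le C\delta^q$, and the same holds for $\bar\phi$.

The first term of $T_x$ is at most $\|\phi(H_\beta)e_x\|$. By (3.2), the expectation of the second is at most
$$\sum_w\mathbb E\,|R(w,x)|\,\|\bar\phi(H_\beta)e_w\|\le C\sum_w\min\{\delta^q,e^{-c|x-w|}\}\le C\delta^{q(1-\theta)}.$$
This proves (7.6). For the last assertion, use $\min(a,b)\le a^{1-\theta}b^\theta$, $N\theta>1$ and $\delta^{-2\theta}\le\tau^{2\theta}$. ∎

Apply Lemma 10 to $f/\delta$ with $\tau=1/\delta$, and to $\phi_{1/\epsilon}$ with $\tau=1/\epsilon$. Lemma 9 then gives
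$$\mathbb E|j(t)-\beta\sigma_H|\le CL\,\delta^{1+q-3\theta},\qquad|\beta|\,\mathbb E|\sigma-\sigma_H|\le CL\,\epsilon^{1-3\theta}\delta^q.\tag{7.7}$$

## 8. Proofs of the theorems

### Proof of Theorem 1

Choose the parameters of §2 with $\gamma=1$ and $\beta_1\le\frac12$. Take $\beta_0$ from Proposition 7 with $N=1+14/\theta$. Then §7 applies for $|\beta|\le\beta_0$.

**Parts (a) and (b) for $|\beta|\ge\epsilon^{1+\theta}$.** Put $b=|\beta|+\epsilon\le1$. Then $\delta\le2b^{1-\theta}$ and $|\beta|\ge b^{1+\theta}/4$. Divide (7.7) by $|\beta|$, and use $L\le C\epsilon^{-\theta}$ in the second estimate:
$$\mathbb E|\beta^{-1}j(t)-\sigma_H|\le CL\,b^{q-6\theta},$$
$$\mathbb E|\sigma-\sigma_H|\le C\epsilon^{1-4\theta}b^{q-1-2\theta}\le C\epsilon^{1-6\theta}b^{q-1}.$$
Since $\kappa=6\theta$, these are the claimed bounds.

**Parts (a) and (b) for $|\beta|<h:=\epsilon^{1+\theta}$.** Let $F(\beta)$ denote either $\sigma(\beta,\epsilon)-\sigma_H$ or $\beta^{-1}j(t)-\sigma_H$. Fix an integer $n\ge4/\theta$. For small $\epsilon$ we have $nh\le\min(\epsilon,\beta_0)$. Lagrange interpolation at $h,2h,\dots,nh$ gives
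$$|F(\beta)|\le C_n\sum_{k=1}^n|F(kh)|+C_nh^n\sup_{|\beta'|\le nh}|F^{(n)}(\beta')|.$$
By (4.2), the last term has expectation at most $C\epsilon^{n\theta-3}\le C\epsilon$. The previous case applies at each node, and there $\epsilon\le kh+\epsilon\le2\epsilon$. This completes (a) and (b).

**Part (c).** Use (7.3) and (7.6) with $\tau=1/\epsilon$. The terms $T_x$ with $|x_1|\le\epsilon^{-\theta}$ sum to at most $CL\epsilon^{-\theta}$. The sum of the others has expectation at most
$$CL\,\epsilon^{-1+\theta(N-1)}\le C\epsilon^{12}.$$
By Markov's inequality,
$$\mathbb P\big(|\beta|\,|\sigma-\sigma_H|>C\epsilon^{1-2\theta}\big)\le C\epsilon^{12}.$$

Cover $[-\beta_0,\beta_0]\times[2^{-k-1},2^{-k}]$ by a grid of mesh $2^{-6k}$. It has at most $C2^{11k}$ points. By Borel–Cantelli, almost surely $|\beta||\sigma-\sigma_H|\le C\epsilon^{1-2\theta}$ at all grid points for all large $k$.

By (4.2), the gradient of $\beta(\sigma-\sigma_H)$ on this rectangle is at most $C(A+|\sigma_H|)2^{5k}$. Passing to the nearest grid point therefore costs at most $C(A+|\sigma_H|)\epsilon$. The finitely many remaining $k$ are covered by (4.2) with $n=0$. ∎

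### Proof of Theorem 2

Here $v=1$. Take $\beta_1=|\beta|$. Choose $|I|$ slightly larger than $2|\beta|$, so that the assumed bound for $H_\beta$ holds on $I_\beta$. Then choose $\gamma$ small enough for the condition in §2.

For $E\in I_\beta$ and $0<\eta\le1$, the assumed bound gives
$$\mathbb E\|[\Lambda_1,G_\beta(E\pm i\eta)]e_y\|\le C\eta^{-1}e^{-c|y_1|}.$$
By (2.2), estimate (6.1) holds for this $\beta$ and every $N$. So §7 applies, and the second estimate in (7.7) proves the theorem. ∎

### Proof of Proposition 3

Pair each site $x$ having odd $x_1$ with the site $x+(1,1)$. Let $H$ be the direct sum over these pairs of the matrices
$$\omega\begin{pmatrix}1&1\\1&-1\end{pmatrix}.$$
The variables $\omega$ are independent, with $\mathbb P(\omega\le s)=s^{q'}$ for $s\in[0,1]$. Take $E_F=0$. Since $q<q'$, we have $\sup_E\mathbb E|\omega-E|^{-q}<\infty$. Hence (H1)–(H3) hold with $r=1$.

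Only the pair $\{(-1,-1),(0,0)\}$ is cut by both switches, so only it contributes to $j$ and $\sigma_H$. On this pair $\Lambda_1=\Lambda_2$. Thus $\sigma_H=0$ and
$$\sigma=\frac\epsilon\beta\operatorname{tr}\Lambda_1(\rho_{1/\epsilon}-\rho_0),$$
with the trace taken over the pair.

The level spacing on the pair is $2\sqrt2\,\omega$, and the matrix element of $\Lambda_1$ between the two eigenvectors has squared modulus $\frac18$. Formula (4.1) and an integration by parts give
$$\lim_{\beta\to0}\sigma=\Phi(2\sqrt2\,\omega/\epsilon),\qquad\Phi(u)=\frac1{4u}\int g'(s)\big[\cos(u(1-s))-\cos(us)\big]ds.$$
The two terms in the integral are cosine transforms of nonzero functions supported in $[1,2]$ and $[0,1]$ respectively. So $\Phi$ does not vanish identically, and $|\Phi|\ge c$ on some interval $[u_1,u_2]\subset(0,\infty)$.

For small $\epsilon$, the variable $2\sqrt2\,\omega/\epsilon$ lies in that interval with probability at least $c\,\epsilon^{q'}$. Fatou's lemma completes the proof. ∎
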